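\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator*{\Lim}{Lim}

\begin{document}

\title[Variable speed branching Brownian motion]{Variable speed branching Brownian motion.\\ Extremal processes for general speed functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the extremal process of variable speed branching Brownian motion, centred at a quantile of the maximum, converges for every speed function with a finite slope at $0$ and a non-zero slope at $1$. In between, the function may touch or cross the diagonal, be strictly concave, or jump. The limit is a decorated Cox process determined by four numbers: the slopes of the speed function and of its concave hull at the two endpoints. In the weak correlation regime we also compute the centring, and so recover the theorem of Bovier and Hartung under weaker regularity assumptions. The proof uses stochastic calculus for the logarithmic derivative of the solution of the F-KPP equation.
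\end{abstract}

\maketitle

\section{Introduction}

Gaussian fields on trees are among the few strongly correlated models whose extremes can be described in detail. The best known examples are the generalised random energy models (GREM) of spin glass theory \cite{Ru,BK1,BK2} and branching Brownian motion (BBM). Variable speed BBM, which goes back to Derrida and Spohn \cite{DS}, contains versions of both. Its covariance is an arbitrary increasing function of the genealogical overlap, and the basic problem, posed in \cite{BH15}, is to describe the extremal process in terms of this function.

The model is defined as follows. Take a continuous-time Galton--Watson tree with branching rate one and offspring law $(p_k)_{k\ge1}$ of mean $2$ and finite variance. Let $n(t)$ be the number of individuals at time $t$. Let $d(i,j)$ be the time at which the lines of descent of $i$ and $j$ separate, with $d(i,i)=t$. A \emph{speed function} is a non-decreasing right-continuous map $A:[0,1]\to[0,1]$ with $A(0)=0$ and $A(1)=1$. Put
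\begin{equation}
V(s)=tA(s/t),\qquad v(r)=t-V(t-r).
\end{equation}
Given the tree, $(x_i(t))_{i\le n(t)}$ is the centred Gaussian vector with covariance $V(d(i,j))$. In other words, particles move as Brownian motions run with the clock $V$. The choice $A(x)=x$ gives standard BBM, which we denote by $\bar x$.

For standard BBM the law of the maximum was found by Bramson \cite{Br} and Lalley and Sellke \cite{LS}, and the extremal process by A\"id\'ekon et al.\ \cite{ABBS} and Arguin et al.\ \cite{ABK}. Bovier and Hartung obtained the extremal process for two speeds \cite{BH14}, and then in the \emph{weak correlation regime} \cite{BH15}, where $A(x)<x$ on $(0,1)$, $A'(0)<1<A'(1)$, and second order bounds hold at the endpoints. Their clusters were studied further in \cite{BBCM}. Families of speed functions that depend on $t$ and approach the identity were treated in \cite{BH20} and by Alban et al.\ \cite{ABGH}. These families are either piecewise linear and concave, or lie strictly below the diagonal.

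Less is known when the concave hull of $A$ is curved. Fang and Zeitouni \cite{FZ} found a correction of order $t^{1/3}$ to the maximum. For smooth, strictly concave $A$, Maillard and Zeitouni \cite{MZ} determined the centring up to $O(1)$ and proved that the maximum converges in law. Related expansions and tightness results are in \cite{Ma,Ou,Xie}. To our knowledge the extremal process has not been obtained in the strictly concave case. Nor has the limit law of the maximum been found for a general $A$, even in the critical cases $A(x)\le x$ left open in \cite{BH15}.

Here we treat all these cases by one argument, with no assumption on $A$ in the interior of $[0,1]$.

\subsection{Results}
We use two conditions.
\begin{itemize}
\item[(A1)] The derivative $A'(0)=\sigma_b^2$ exists and is finite.
\item[(A2)] The derivative $A'(1)=\sigma_e^2$ exists in $(0,\infty]$.
\end{itemize}
The slopes of the concave hull of $A$ at $0$ and $1$ are
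\begin{equation}
a_b=\sup_{x>0}\frac{A(x)}x\ge1,\qquad a_e=\inf_{x<1}\frac{1-A(x)}{1-x}\le1 .
\end{equation}
Condition (A1) gives $a_b<\infty$, and (A2) gives $a_e>0$. Set
\begin{equation}
\beta_b=\sqrt{2/a_b},\quad \beta_e=\sqrt{2/a_e},\quad \alpha=\beta_b/\beta_e,\quad
\theta=\beta_b\sigma_b,\quad \rho=\beta_e\sigma_e .
\end{equation}
Then $0<\alpha\le1$ and $0\le\theta\le\sqrt2\le\rho\le\infty$.

The limit is built from three objects. The first is the martingale limit
\begin{equation}
Y_\theta=\lim_{s\to\infty}
\begin{cases}
\sum_{i\le n(s)}e^{\theta\bar x_i(s)-(1+\theta^2/2)s},&\theta<\sqrt2,\\
\sum_{i\le n(s)}(\sqrt2s-\bar x_i(s))e^{\sqrt2\bar x_i(s)-2s},&\theta=\sqrt2 .
\end{cases}
\end{equation}
It is almost surely positive and finite, and $\E Y_\theta=1$ if $\theta<\sqrt2$ \cite{LS,Ky}. The second is a stable random variable $\mathcal S_\alpha>0$ with $\E e^{-q\mathcal S_\alpha}=e^{-q^\alpha}$; thus $\mathcal S_1=1$. The third is a cluster process. Let $\bar M(r)=\max_k\bar x_k(r)$ and $\sqrt2\le\rho<\infty$. Conditionally on $\bar M(r)>\rho r$,
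\begin{equation}\label{cluster}
\Big(\bar M(r)-\rho r,\ \sum_k\delta_{\bar x_k(r)-\bar M(r)}\Big)\longrightarrow(\mathbf e,\Lambda)
\end{equation}
in law as $r\to\infty$. Here $\mathbf e$ is exponential with parameter $\rho$ and independent of the point process $\Lambda=\sum_j\delta_{\Lambda_j}$. This is proved in \cite{ABK} for $\rho=\sqrt2$ and in \cite[Section 7]{BH14} for $\rho>\sqrt2$; see also \cite{CR}.

\begin{theorem}\label{main}
Let $A$ be any speed function satisfying (A1). Define $m(t)$ by
$\PP(\max_kx_k(t)\le m(t))=\E e^{-Y_\theta}$.
\begin{itemize}
\item[(i)] For all $x\in\R$,
\begin{equation}
\lim_{t\to\infty}\PP\Big(\max_{k\le n(t)}x_k(t)-m(t)\le x\Big)=\E\exp\big(-Y_\theta e^{-\beta_bx}\big).
\end{equation}
\item[(ii)] If (A2) also holds, then, in law as $t\to\infty$,
\begin{equation}\label{limit}
\sum_{k\le n(t)}\delta_{x_k(t)-m(t)}\longrightarrow\sum_{i,j}\delta_{\pi_i+\sigma_e\Lambda^{(i)}_j}.
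\end{equation}
The $\pi_i$ are the atoms of a Cox process directed by
$Y_\theta^{1/\alpha}\mathcal S_\alpha\,\beta_ee^{-\beta_ex}dx$, where $\mathcal S_\alpha$ is independent of $Y_\theta$. The $\Lambda^{(i)}$ are copies of $\Lambda$, independent of each other and of the Cox process.
\item[(iii)] If $\sigma_e=\infty$, then (ii) holds with each cluster replaced by a single atom at $0$.
\end{itemize}
\end{theorem}

In the weak correlation regime $a_b=a_e=1$, so $\alpha=1$, and the centring can be computed. Let $\tilde m(t)=\sqrt2t-\frac1{2\sqrt2}\log t$, and let $B$ be a standard Brownian motion.

\begin{theorem}\label{weak}
Assume (A1), (A2), $A(x)<x$ on $(0,1)$, and $\sigma_b<1<\sigma_e$. Then
\begin{equation}\label{chi}
m(t)=\tilde m(t)+\frac1{\sqrt2}\log\frac{\chi}{\sqrt{4\pi}}+o(1),\qquad
\chi=\lim_{r\to\infty}\frac{\PP(\bar M(r)>\rho r)}{e^r\,\PP(B_r>\rho r)}>0,
\end{equation}
where $\chi=1$ if $\sigma_e=\infty$.
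\end{theorem}

\begin{remark}
The two theorems together contain the main theorem of \cite{BH15}, with differentiability in place of the second order bounds. For every $A$ with $A(x)\le x$, whatever its contact with the diagonal, Theorem \ref{main} gives $\alpha=1$ and a limit depending only on $\sigma_b$ and $\sigma_e$. For concave $A$ it gives $\theta=\rho=\sqrt2$ and $\alpha=\sigma_e/\sigma_b$. Thus the whole interior of a concave speed function is seen only through one stable variable. For step functions this variable is familiar from Ruelle's cascades \cite{Ru,BK1}.
\end{remark}

\begin{remark}
The speed function may depend on $t$. The proof of Theorem \ref{main} uses only the following consequences of (A1) and (A2), as $t\to\infty$:
\begin{itemize}
\item[(H1)] $V(s)\to\sigma_b^2s$ for each $s>0$, and $\sup_{1\le s\le t}V(s)/s\to a_b<\infty$;
\item[(H2)] $v(r)\to\sigma_e^2r$ for each $r>0$, and $\inf_{1\le r\le t}v(r)/r\to a_e>0$.
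\end{itemize}
\end{remark}

\begin{remark}
If $A'(0)=\infty$, no centring makes the maximum tight, because the displacement before the first branching has diverging variance. The case $A'(1)=0$ is covered by (i) but not by (ii). Outside the setting of Theorem \ref{weak} we give no expansion of $m(t)$. Its form depends on the whole of $A$, and in the cases treated in \cite{MZ,BH20,ABGH} it can be read off from those papers.
\end{remark}

\subsection{Outline of the proof}
We never locate the maximum. Instead we study the slope $\lambda=-\partial_x\log u$ of its tail function $u$ along a line of descent that ends above a given level. Along this path $\lambda$ is a submartingale, and $\log u$ has a drift that is quadratic in $\lambda$. These two facts show that the tail of the maximum has exponent $\beta_b$. They also show that the path has velocity $\beta_e\sigma_e^2$ during its last units of time. Both estimates are in Section 2.

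Section 3 reduces Theorem \ref{main} to two propositions, which are proved in Section 4. The exponent $\beta_b$ forces every subsequential limit of $u$ to be a travelling wave. The final velocity lets us compare a general Laplace transform with $u$ using only results on standard BBM. Section 5 contains the proofs of two auxiliary lemmata.

Several ingredients are classical. The Feynman--Kac approach is Bramson's \cite{Br}, and tilted paths of this kind appear in \cite{CR,BBCM}. Lemma \ref{upper} is a relative of Hamilton's gradient estimate \cite{Ha}, and its proof follows the stochastic approach to such estimates \cite{AT}. Identifying a front through compactness and a classification of limits is standard for the F-KPP equation, see e.g.\ \cite{HNRR}. Our classification uses multiplicative martingales as in \cite{LS,Ne}. The last step uses Bramson's approximation in the manner of \cite{ABK,BH14}.

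\section{Localization of paths}

We assume (H1) throughout, and (H2) whenever $\beta_e$ or $\sigma_e$ appears. Positive constants $c,C$ may change from line to line and do not depend on $t$, which is always taken large.

There are times $s_t,r_t\le t$, tending to infinity, such that
\begin{equation}\label{times}
V(s_t)/s_t\to a_b,\qquad v(r_t)/r_t\to a_e .
\end{equation}
Indeed, if $\sigma_b^2=a_b$, any $s_t$ that diverges slowly enough will do. Otherwise the near-maximisers in (H1) must diverge, since $V(s)/s\to\sigma_b^2<a_b$ uniformly on compact subsets of $[1,\infty)$. The same argument gives $r_t$.

We may assume that \emph{$V$ is smooth with $V'>0$}. To see this, choose such a function $V^\epsilon$ with $V^\epsilon(0)=0$, $V^\epsilon(t)=t$ and
\begin{equation}\label{smooth}
V((s-\epsilon)\vee0)-\epsilon\le V^\epsilon(s)\le V((s+\epsilon)\wedge t)+\epsilon .
\end{equation}
Branching times are almost surely continuity points of $V$, so the covariance matrices converge as $\epsilon\to0$ for fixed $t$. For small enough $\epsilon=\epsilon_t\le1/t$, we can therefore couple the two models on the same tree so that all final positions differ by at most $1/t$ with probability at least $1-1/t$. Conditions (H1) and (H2) are preserved. The limit law in Theorem \ref{main}(i) is continuous and strictly increasing, so once it is proved for the smooth model, the two centrings differ by $o(1)$.

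\subsection{The tilted path}
Let $f(u)=1-u-\sum_kp_k(1-u)^k$, a concave function on $[0,1]$. With $\bar p_j=\sum_{k>j}p_k$, put
\[
\kappa(u)=1-\frac{f(u)}u=\sum_{j\ge1}\bar p_j\big(1-(1-u)^j\big).
\]
Then $0\le\kappa\le1$ and $c\le\kappa'\le C$, so that $cu\le\kappa(u)\le Cu$.

Let $\GG$ be the set of non-increasing functions $g:\R\to[0,1]$ that vanish on $[0,\infty)$ and equal $1$ near $-\infty$. Take a particle alive at time $s$, and let $y_k$ be the displacements during $[s,t]$ of its descendants. For $g\in\GG$ set
\[
u_g(s,x)=1-\E\prod_k\big(1-g(x-y_k)\big).
\]
For $g=\one_{(-\infty,0)}$ we write $u$. Thus $u(s,x)=\PP(\max_ky_k>x)$ and $u_g\le u$. By McKean's argument \cite{McK}, $u_g$ is a smooth solution on $[0,t)\times\R$ of
\begin{equation}\label{kpp}
\partial_su_g+\tfrac12V'(s)\partial_x^2u_g+f(u_g)=0,\qquad u_g(t,\cdot)=g .
\end{equation}
The derivative $\partial_xu$ is bounded on $[0,s]\times\R$ for $s<t$, since the maximum of $n$ Gaussians of variance $v$ has density at most $n/\sqrt{2\pi v}$. Define
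\[
L=-\log u\ge0,\qquad\lambda=\partial_xL\ge0 .
\]

Under $P_{s,x}$, let $Z$ be a Brownian motion run with the clock $V$ from $Z_s=x$, with filtration $(\FF_q)$. The Feynman--Kac formula reads
\begin{equation}\label{fk}
u_g(s,x)=E_{s,x}\Big[\exp\Big(\int_s^t\big(1-\kappa(u_g(q,Z_q))\big)dq\Big)g(Z_t)\Big].
\end{equation}
In particular,
\begin{equation}\label{apriori}
P_{s,x}(Z_t<0)\le u(s,x)\le\bar u(s,x):=e^{t-s}P_{s,x}(Z_t<0).
\end{equation}

We write the next definitions for the starting time $0$; other starting times are treated in the same way. Let $K_s=\int_0^s\kappa(u(q,Z_q))dq$. Then $e^{s-K_s}u(s,Z_s)$ is a bounded martingale on $[0,t]$. Define the \emph{tilted law} $Q=Q_{0,x}$ by
\[
\frac{dQ}{dP_{0,x}}\Big|_{\FF_s}=e^{s-K_s}\frac{u(s,Z_s)}{u(0,x)} .
\]
The laws $Q_{s,x}$ form a strong Markov family, and $Z_t<0$ almost surely under each of them. One may think of $Z$ as the distance from the level $x$ to a line of descent that ends above $x$.

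Write $L_s=L(s,Z_s)$ and $\lambda_s=\lambda(s,Z_s)$. By Girsanov's theorem and It\^o's formula, for $s<t$,
\begin{align}
Z_s&=x-\int_0^s\lambda_q\,dV(q)+W_s,\label{Z}\\
L_s&=L_0+s-K_s-\tfrac12I_s+M_s.\label{L}
\end{align}
Here $W$ is a continuous $Q$-martingale with bracket $V$, and $M_s=\int_0^s\lambda_q\,dW_q$ has bracket $I_s=\int_0^s\lambda_q^2\,dV(q)$.

The function $-\partial_xu=\lambda u$ solves the linearisation of \eqref{kpp}, whose potential is $f'(u)=1-\kappa(u)-u\kappa'(u)$. Hence
\begin{equation}\label{mart}
\lambda_se^{-H_s}\ \text{ is a $Q$-martingale on $[0,t)$},\qquad H_s=\int_0^s(u\kappa'(u))(q,Z_q)\,dq .
\end{equation}
Note that $0\le H_s\le CK_s$. Since $H$ increases, $\lambda_s$ is a submartingale.

\subsection{Bounds on the slope}

\begin{lemma}\label{upper}
For $0\le s<s'\le t$ and $x\in\R$,
\[
\lambda(s,x)^2\le\frac{2\,(s'-s+L(s,x))}{V(s')-V(s)} .
\]
\end{lemma}

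\begin{proof}
We may take $s=0$ and, by continuity, $s'<t$. Stop \eqref{L} at time $s'$ or when $I$ reaches $n$, and take expectations. Since $L,K\ge0$, letting $n\to\infty$ gives $E_QI_{s'}\le2(s'+L_0)$. On the other hand $E_Q\lambda_q^2\ge(E_Q\lambda_q)^2\ge\lambda_0^2$, so $E_QI_{s'}\ge\lambda_0^2V(s')$.
\end{proof}

By \eqref{apriori}, $L(t-r,x)\le C+x_+^2/v(r)$. Under (H2), Lemma \ref{upper} with $s'=t$ therefore gives
\begin{equation}\label{endslope}
\lambda(t-r,x)\le C\big(1+x_+/v(r)\big),\qquad1\le r\le t .
\end{equation}

\begin{lemma}\label{lower}
Let $a,\beta>0$ with $\beta^2a<2$. There is $\ell<\infty$, depending only on $a$, $\beta$ and the offspring law, with the following property. If $V(s+h)-V(s)\le a(h+1)$ for all $0\le h\le t-s$, and $L(s,x)\ge\ell$, then $\lambda(s,x)\ge\beta$.
\end{lemma}

\begin{proof}
Take $s=0$. Choose $\beta'>\beta$ and $\eta>0$ with $(1+\eta)\beta'^2a/2\le1-\eta$. Let $S$ be the first time at which $\lambda_q\ge\beta'$, with $S=t$ if there is none. The maximal inequality for $\exp(-\eta M-\eta^2I/2)$ shows that the event
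\[
G=\{M_q\ge-\eta I_q/2-L_0/2\ \text{ for all }q<t\}
\]
has $Q$-probability at least $1-e^{-\eta L_0/2}$. On $G$, \eqref{L} gives
\begin{equation}\label{Llow}
L_q\ge L_0/2-1+\eta q-K_q,\qquad q<S .
\end{equation}
Since $K_q'\le Ce^{-L_q}$, we get $K'_qe^{-K_q}\le Ce^{-L_0/2-\eta q}$. Integration gives $1-e^{-K_S}\le C\eta^{-1}e^{-L_0/2}$. Thus $K_S\le\delta$ on $G$, where $\delta=\delta(L_0)\to0$ as $L_0\to\infty$.

For large $L_0$, \eqref{Llow} now shows that $L_q\ge1$ for $q<S$. But $L_q\to0$ as $q\uparrow t$, because $Z_t<0$. So $S<t$ on $G$. By \eqref{mart} and optional stopping,
\[
\lambda_0\ge E_Q\big[\lambda_Se^{-H_S};S<t\big]\ge\beta'e^{-C\delta}\big(1-e^{-\eta L_0/2}\big).
\]
The right side exceeds $\beta$ when $L_0$ is large.
\end{proof}

\subsection{The final part of the path}
Let $P^*_{s,z}=P_{s,z}(\,\cdot\mid Z_t<0)$. Under $P^*_{t-r,z}$ we have, for $0\le q\le r$,
\begin{equation}\label{bridge}
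Z_{t-q}=\frac{v(q)}{v(r)}z+\Big(1-\frac{v(q)}{v(r)}\Big)Z_t+\xi_q ,
\end{equation}
where $\xi_q$ is a centred Gaussian of variance $v(q)(1-v(q)/v(r))$, independent of $Z_t$. For $z,d\ge0$,
\begin{equation}\label{over}
P^*_{t-r,z}(Z_t<-d)\le e^{-dz/v(r)} .
\end{equation}
With $K$ counted from the starting time, \eqref{fk} gives
\begin{equation}\label{density}
\frac u{\bar u}(s,z)=E^*_{s,z}e^{-K_t},\qquad\frac{dQ_{s,z}}{dP^*_{s,z}}\le\frac{\bar u}u(s,z).
\end{equation}
The proof of the next lemma is given in Section 5.

\begin{lemma}\label{linear}
For $\beta>\beta_e$ there is $c>0$ such that $u(t-r,z)\ge c\,\bar u(t-r,z)$ whenever $1\le r\le t$ and $z\ge\beta v(r)$.
\end{lemma}

\begin{proposition}\label{loc}
Suppose that $\max_kx_k(t)-y_t$ is tight and $\liminf_tu(0,y_t)>0$. Let $Q=Q_{0,y_t}$. For each $\beta>\beta_e$ there is $C_\beta$ such that, for $1\le r\le t$ and $\zeta\ge0$,
\begin{equation}\label{tail}
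Q\big(Z_{t-r}>\beta v(r)+\zeta\big)\le C_\beta e^{-\zeta^2/(2v(r))},
\end{equation}
and, for every fixed $r\ge1$,
\begin{equation}\label{velocity}
\limsup_{t\to\infty}E_Q\Big|\frac{Z_{t-r}}{v(r)}-\beta_e\Big|\le2(\beta-\beta_e)+\frac{C_\beta}{\sigma_e\sqrt r}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the upper bound.} By \eqref{apriori}, $u(0,\beta t)\le e^{t-\beta^2t/2}\to0$. Hence $Z_0=y_t<\beta v(t)$. Let $T$ be the first time with $Z_T=\beta v(t-T)$. The event in \eqref{tail} implies $T\le t-r$. By Lemma \ref{linear} and \eqref{density}, the law of the path after such a time $T$ is at most $c^{-1}P^*_{T,Z_T}$. Under the latter, \eqref{bridge} gives $Z_{t-r}\le\beta v(r)+\xi_r$. This proves \eqref{tail}.

\emph{Step 2: $K_t$ is tight and $E_Q|Z_t|\le C$.} For $d\ge0$ let
\[
R_s=\frac{u(s,Z_s+d)}{u(s,Z_s)},\qquad K^d_s=\int_0^s\kappa(u(q,Z_q+d))dq\le K_s .
\]
Since $u(\cdot,\cdot+d)$ also solves the equation in \eqref{kpp}, $N_s=R_se^{K_s-K_s^d}$ is a $Q$-martingale on $[0,t]$. The assumptions on $y_t$ and Lemma \ref{lower} give $N_0\le Ce^{-cd}$, uniformly in $d\ge0$. As $N_t\ge\one_{\{Z_t<-d\}}$, it follows that $E_Q|Z_t|\le C$.

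Fix $\delta>0$ such that $\kappa(\delta u)\le\kappa(u)/2$ on $[0,1]$. With probability at least $1-Ce^{-cd}/\delta$ we have $\sup_sN_s\le\delta$. On that event $R_s\le\delta$ for all $s$, so $K^d\le K/2$, and therefore $e^{K_{t-1}/2}\le\delta/R_{t-1}$. For fixed $d$, the variable $1/R_{t-1}$ is tight by \eqref{endslope} and \eqref{tail}. Since $d$ is arbitrary and $K_t\le K_{t-1}+1$, the variable $K_t$ is tight.

\emph{Step 3: the lower bound.} Fix $r\ge1$ and $0<\beta'<\beta_e$, and take $r_t$ from \eqref{times}. Let $S$ be the first time in $[t-r_t,t-r]$ at which $\lambda_s\ge\beta'$, with $S=\infty$ if there is none. We claim that
\[
G=\{S=\infty,\ Z_{t-r}<\beta'v(r)\}
\]
has probability tending to zero. The increment $M'=M_{S\wedge(t-r)}-M_{t-r_t}$ has second moment at most $\beta'^2v(r_t)=O(r_t)$. On $G$, \eqref{L} gives
\[
L_{t-r}\ge r_t-r-K_t-\tfrac12\beta'^2\big(v(r_t)-v(r)\big)+M' .
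\]
Also on $G$, the first inequality in \eqref{apriori} gives
\[
L_{t-r}\le\tfrac12\beta'^2v(r)+\log\big(1+\beta'\sqrt{v(r)}\big)+C .
\]
Together these imply
\[
r_t\big(1-\beta'^2/\beta_e^2+o(1)\big)\le K_t+|M'|+O(\log r_t)\quad\text{on }G .
\]
The right side is $o(r_t)$ in probability by Step 2, which proves the claim.

Let $J=\int_{t-r}^t\lambda_s\,dV(s)\ge0$. On $\{S<\infty\}$ the submartingale property gives $E_Q[J\mid\FF_S]\ge\beta'v(r)$. By \eqref{Z},
\[
E_Q[J\mid\FF_{t-r}]=Z_{t-r}-E_Q[Z_t\mid\FF_{t-r}]\ge Z_{t-r},
\]
and this is at least $\beta'v(r)$ on $\{S=\infty\}\setminus G$. Hence
\[
E_QZ_{t-r}=E_QJ+E_QZ_t\ge\beta'v(r)\big(1-Q(G)\big)-C .
\]
Put $X=Z_{t-r}/v(r)$. Letting $t\to\infty$ and $\beta'\uparrow\beta_e$, we get $\liminf_tE_QX\ge\beta_e-C/(\sigma_e^2r)$. By \eqref{tail}, $E_Q(X-\beta_e)_+\le\beta-\beta_e+C_\beta v(r)^{-1/2}$. Now \eqref{velocity} follows from the identity $|y|=2y_+-y$.
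\end{proof}

\section{Proof of Theorem \ref{main}}

We deduce the theorem from two propositions, which are proved in the next section. Write
\[
w(x)=1-\E\exp\big(-Y_\theta e^{-\beta_bx}\big),
\]
so that $u(0,m(t))=w(0)$.

\begin{proposition}\label{max}
Under (H1), $u(0,m(t)+x)\to w(x)$ for all $x\in\R$.
\end{proposition}

For $g\in\GG$ define
\begin{equation}\label{Gamma}
\Gamma_g=\int_0^\infty\beta_ee^{-\beta_ez}\,\E\Big[1-\prod_j\big(1-g(-z-\sigma_e\Lambda_j)\big)\Big]dz,
\qquad d_g=\frac{\log\Gamma_g}{\beta_e}.
\end{equation}
If $\sigma_e=\infty$, the points $\sigma_e\Lambda_j$ are replaced by the single point $0$, here and below. Note that $0<\Gamma_g\le1$.

\begin{proposition}\label{laplace}
Under (H1) and (H2), $u_g(0,m(t)+x+d_g)\to w(x)$ for all $g\in\GG$ and $x\in\R$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (i) is Proposition \ref{max}. For (ii) and (iii), let $\phi:\R\to[0,\infty]$ be non-decreasing, zero near $-\infty$ and infinite near $+\infty$. Choose $x$ such that $\phi=0$ on $(-\infty,x]$, and put $g(z)=1-e^{-\phi(x-z)}$. Then $g\in\GG$, and by Proposition \ref{laplace},
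\begin{align*}
\E\exp\Big(-\sum_k\phi(x_k(t)-m(t))\Big)&=1-u_g(0,m(t)+x)\\
&\longrightarrow1-w(x-d_g)=\E\exp\big(-Y_\theta\,\Gamma(\phi)^\alpha\big),
\end{align*}
where
\[
\Gamma(\phi)=e^{-\beta_ex}\Gamma_g=\int_\R\beta_ee^{-\beta_ez}\,\E\Big[1-e^{-\sum_j\phi(z+\sigma_e\Lambda_j)}\Big]dz .
\]
The limit equals $\E\exp(-Y_\theta^{1/\alpha}\mathcal S_\alpha\Gamma(\phi))$. This is the Laplace functional of the right side of \eqref{limit}.

Apply this to $\phi=\sum_{l\le k}c_l\one_{(z_l,\infty)}+\infty\cdot\one_{(b,\infty)}$ with $c_l\ge0$, and let $b\to\infty$. The maximum is tight by (i), and the limit process has finitely many points above each level. So the numbers of points above $z_1,\dots,z_k$ converge jointly in law. This implies \eqref{limit}.
\end{proof}

\section{Proofs of Propositions \ref{max} and \ref{laplace} and of Theorem \ref{weak}}

\subsection{The law of the maximum}
We use the classical description of travelling waves \cite{McK,LS,Ky}. For $0<\theta\le\sqrt2$, the non-increasing solutions of
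\begin{equation}\label{wave}
\tfrac12\varphi''+\Big(\frac\theta2+\frac1\theta\Big)\varphi'+f(\varphi)=0,\qquad\varphi(-\infty)=1,\quad\varphi(+\infty)=0,
\end{equation}
are exactly the translates of $1-\E\exp(-Y_\theta e^{-\theta x})$.

\begin{proof}[Proof of Proposition \ref{max}]
\emph{Step 1: subsequential limits.} Lemma \ref{upper} with $s'=s_t$ gives, for fixed $s$ and uniformly in $x$,
\begin{equation}\label{slope0}
\lambda(s,x)^2\le\big(\beta_b^2+o(1)\big)\big(1+L(s,x)/s_t\big).
\end{equation}
So $u(s,\cdot)$ and $\sqrt{1+L(s,\cdot)}$ are Lipschitz, uniformly in large $t$. Every sequence $t\to\infty$ therefore has a subsequence along which $u(s,m(t)+\cdot)\to U(s,\cdot)$ locally uniformly, for all rational $s\ge0$. It suffices to show that $U(0,\cdot)=w$. Until Step 4 all times are rational.

We have $U(0,0)=w(0)\in(0,1)$. The branching property and (H1) give
\begin{equation}\label{rec}
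1-U(s,x)=\E\prod_{i\le n(h)}\big(1-U(s+h,x-\sigma_b\bar x_i(h))\big).
\end{equation}
Integrating \eqref{slope0}, we get
\begin{equation}\label{flat}
U(s,x+z)\ge e^{-\beta_bz}U(s,x),\qquad z\ge0 .
\end{equation}
By \eqref{rec} no $U(s,\cdot)$ vanishes identically, so $U>0$ by \eqref{flat} and monotonicity.

For fixed $s$ and $a>a_b$, the hypothesis of Lemma \ref{lower} on $V$ holds for large $t$. This follows from the first part of (H1) for bounded $h$, and from the second part for large $h$. Hence for each $0<\beta<\beta_b$ there is $\delta_\beta>0$, independent of $s$, such that
\begin{equation}\label{steep}
U(s,x)<\delta_\beta\quad\Longrightarrow\quad U(s,x+z)\le e^{-\beta z}U(s,x)\ \text{ for all }z\ge0 .
\end{equation}

Let $U_\pm(s)=U(s,\pm\infty)$. By \eqref{rec}, $1-U_\pm(0)=\E(1-U_\pm(s))^{n(s)}$. Since $n(s)\to\infty$, the inequality $U_\pm(0)<1$ implies $U_\pm(s)\to0$. This applies to $U_+$. Then \eqref{steep} gives $U_+(s)=0$ for large $s$, and so $U_+(0)=0$. If $U_-(0)<1$, then $U(s,\cdot)<\delta_\beta$ everywhere for large $s$. By \eqref{steep} we would have $U(s,x)\le e^{-\beta z}U(s,x-z)\to0$ as $z\to\infty$, contradicting $U>0$. So $U(0,\cdot)$ decreases from $1$ to $0$.

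\emph{Step 2: a time shift acts on the tail as a space shift.} From \eqref{rec} and \eqref{flat}, for every $h$,
\begin{equation}\label{comp}
\tfrac12U(s+h,x)\le U(s,x)\le C_h\,U(s+h,x).
\end{equation}
For the left inequality, keep one factor in \eqref{rec}. For the right one, use $1-\prod(1-a_i)\le\sum a_i$.

Fix $h>0$, let $\nu=(1+\theta^2/2)/\beta_b$, and put
\[
U^1(s,x)=U(s+h,x),\qquad U^2(s,x)=U(s,x+\nu h).
\]
We claim that
\begin{equation}\label{ratio}
U^2(s_n,x_n)/U^1(s_n,x_n)\to1\quad\text{whenever }U(s_n,x_n)\to0 .
\end{equation}
Indeed, $\epsilon_n=U^1(s_n,x_n)\to0$ by \eqref{comp}. By \eqref{flat} and \eqref{steep}, the ratio $U^1(s_n,x_n+z)/\epsilon_n$ is at most $e^{\beta_b|z|}$ and converges to $e^{-\beta_bz}$. Dominated convergence in \eqref{rec} then gives
\[
\frac{U^2(s_n,x_n)}{\epsilon_n}\longrightarrow\E\sum_{i\le n(h)}e^{-\beta_b(\nu h-\sigma_b\bar x_i(h))}=e^{-\beta_b\nu h+h+\theta^2h/2}=1 .
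\]

\emph{Step 3: the two shifts agree.} Fix $x$. Both $U^1$ and $U^2$ satisfy \eqref{rec}, so
\[
\Pi^j_k=\prod_{i\le n(k)}\big(1-U^j(k,x-\sigma_b\bar x_i(k))\big),\qquad k=0,1,2,\dots,
\]
are bounded martingales, with limits $\Pi^j_\infty$. Let $\mu_k=\max_iU(k,x-\sigma_b\bar x_i(k))$. On $\{\mu_k\to0\}$, \eqref{ratio} gives $\log\Pi^1_k/\log\Pi^2_k\to1$, hence $\Pi^1_\infty=\Pi^2_\infty$.

Now fix $\delta>0$ and an integer $N$, and suppose $\mu_k\ge\delta$. With a conditional probability that is positive and depends only on $N$, the particle realising $\mu_k$ has at least $N$ descendants at time $k+1$ within distance one of its position. In that case \eqref{flat} and \eqref{comp} give $\Pi^j_{k+1}\le(1-c\delta)^N$ for $j=1,2$, with $c$ independent of $k$ and $N$. By the conditional Borel--Cantelli lemma, this happens infinitely often almost surely on $\{\mu_k\ge\delta\text{ infinitely often}\}$. As $N$ and $\delta$ are arbitrary, $\Pi^1_\infty=\Pi^2_\infty=0$ almost surely on $\{\mu_k\not\to0\}$.

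Thus $\Pi^1_\infty=\Pi^2_\infty$ almost surely. Taking expectations gives $U(h,x)=U(0,x+\nu h)$.

\emph{Step 4: identification.} By \eqref{rec} and Step 3, $\varphi=U(0,\cdot)$ satisfies
\[
1-\varphi(x-\nu h)=\E\prod_{i\le n(h)}\big(1-\varphi(x-\sigma_b\bar x_i(h))\big)
\]
for rational $h\ge0$, and by continuity for all $h\ge0$. If $\sigma_b>0$, McKean's representation shows that $\varphi(\sigma_b\,\cdot)$ is a travelling wave of speed $\nu/\sigma_b=\theta/2+1/\theta$. It therefore solves \eqref{wave}, and $\varphi$ is a translate of $w$. If $\sigma_b=0$, then $\varphi$ solves $-\nu\varphi'=f(\varphi)$. So does $w$, because $Y_0$ has the law of $e^{-h}$ times a sum of $n(h)$ independent copies of $Y_0$. In both cases $\varphi(0)=w(0)$ gives $\varphi=w$.
\end{proof}

\subsection{Comparison of Laplace transforms}
For a quantity depending on $t$ and $r$, let $\Lim$ denote $\limsup_{r\to\infty}\limsup_{t\to\infty}$ if $\sigma_e<\infty$. If $\sigma_e=\infty$, let it denote $\limsup_{t\to\infty}$ with $r=1$. The following lemma is proved in Section 5.

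\begin{lemma}\label{end}
For $g\in\GG$,
\[
\lim_{\epsilon\downarrow0}\ \Lim\ \sup_{|z/v(r)-\beta_e|\le\epsilon}\Big|\frac{u_g(t-r,z+d_g)}{u(t-r,z)}-1\Big|=0 .
\]
If $\rho>\sqrt2$, the limit $\chi$ in \eqref{chi} exists and is positive, and the same statement holds for $|(u/\bar u)(t-r,z)-\chi|$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{laplace}]
Let $y_t=m(t)+x$. By Proposition \ref{max}, we may apply Proposition \ref{loc} to $Q=Q_{0,y_t}$. Put $\tilde u=u_g(\cdot,\cdot+d_g)$. The difference $\tilde u-u$ solves a linear equation with the bounded potential $(f(\tilde u)-f(u))/(\tilde u-u)$. Since $f$ is concave and $f(0)=0$, this potential is at most $f(u)/u=1-\kappa(u)$. The Feynman--Kac formula on $[0,t-r]$ gives
\begin{equation}\label{key}
|\tilde u-u|(0,y_t)\le E_{0,y_t}\big[e^{t-r-K_{t-r}}|\tilde u-u|(t-r,Z_{t-r})\big]=u(0,y_t)\,E_QF,
\end{equation}
where $F=|\tilde u/u-1|(t-r,Z_{t-r})$.

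By \eqref{velocity}, $\Lim E_Q|Z_{t-r}/v(r)-\beta_e|=0$. Lemma \ref{end} then gives $\Lim Q(F>\delta)=0$ for every $\delta>0$. Moreover, $u_g\le u$ and \eqref{endslope} imply
\[
F\le\exp\big(C|d_g|\,(1+(Z_{t-r})_+/v(r))\big).
\]
By \eqref{tail}, the right side is bounded in $L^2(Q)$, uniformly in $r\ge1$ and large $t$. Hence $\Lim E_QF=0$. The left side of \eqref{key} does not depend on $r$, so it tends to zero. Proposition \ref{max} completes the proof.
\end{proof}

\subsection{The centring in the weak correlation regime}

\begin{proof}[Proof of Theorem \ref{weak}]
Here $\beta_b=\beta_e=\sqrt2$ and $\theta<\sqrt2<\rho$. The function $x-A(x)$ is lower semicontinuous and positive on $(0,1)$. Together with $\sigma_b<1<\sigma_e$, this gives $\eta\in(0,1)$ such that $x-A(x)\ge\eta\min(x,1-A(x))$ on $[0,1]$. After the smoothing \eqref{smooth} we still have
\begin{equation}\label{gap}
s-V(s)\ge\eta\mu(s)-1,\qquad\mu(s)=\min(s,v(t-s)).
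\end{equation}
Let $y=\tilde m(t)+d$ with $d\ge0$, and $P^*=P^*_{0,y}$. The Gaussian tail asymptotics give $\bar u(0,y)\to e^{-\sqrt2d}/\sqrt{4\pi}$. By \eqref{density}, it remains to estimate $E^*e^{-K_t}$.

By the Markov property, $E^*e^{-(K_t-K_{t-r})}=E^*[(u/\bar u)(t-r,Z_{t-r})]$. By \eqref{bridge} and \eqref{over}, $\Lim E^*|Z_{t-r}/v(r)-\sqrt2|=0$. So Lemma \ref{end} gives
\begin{equation}\label{lastpart}
\Lim\big|E^*e^{-(K_t-K_{t-r})}-\chi\big|=0 .
\end{equation}

To bound $K_{t-r}$, fix $s$ and write $v=v(t-s)$ and $\zeta_s=Z_s-yv/t$. Exponential tilting of the Gaussian law gives $\bar u(s,z)\le C(1+v)^{-1/2}e^{t-s+v-\sqrt2z}$ for all $z$. Also $t^{v/t}\le1+v$, by concavity of the logarithm. With \eqref{gap} this yields
\[
u(s,Z_s)\le C\exp\big(-\eta\mu(s)-\sqrt2\,dv/t-\sqrt2\zeta_s\big).
\]
By \eqref{bridge}, $\zeta_s\ge Z_t+\xi$, where $\xi$ is a centred Gaussian of variance at most $\mu(s)+1$. Put $k=\eta\mu(s)/4+dv/(2t)$. Then $P^*(\zeta_s<-k)\le Ce^{-ck}$ by \eqref{over}, while $u(s,Z_s)\le Ce^{-ck}$ on the complementary event. Hence
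\[
E^*\kappa(u(s,Z_s))\le C\exp\big(-c\mu(s)-cd\,v(t-s)/t\big).
\]
On $[0,t/2]$ we have $v(t-s)\ge t/2-1$, so the integral over this interval is at most $Ce^{-cd}$. The integral over $[t/2,t-r]$ is at most $Cte^{-ct}+C\int_r^te^{-cv(q)}dq$, whose $\Lim$ is zero by (H2). Thus $\Lim E^*K_{t-r}\le Ce^{-cd}$. With \eqref{lastpart} we obtain
\[
\limsup_{t\to\infty}\big|\sqrt{4\pi}\,e^{\sqrt2d}\,u(0,\tilde m(t)+d)-\chi\big|\le Ce^{-cd}.
\]

For one large $d$, this and Proposition \ref{max} show that $m(t)-\tilde m(t)$ is bounded. Any limit point $\gamma$ of this difference satisfies $\sqrt{4\pi}\,e^{\sqrt2d}w(d-\gamma)\to\chi$ as $d\to\infty$. Since $\E Y_\theta=1$, we have $w(x)\sim e^{-\sqrt2x}$ as $x\to\infty$. Therefore $e^{\sqrt2\gamma}=\chi/\sqrt{4\pi}$.
\end{proof}

\section{Proofs of the auxiliary lemmata}

\begin{proof}[Proof of Lemma \ref{linear}]
Let $0<\beta'<\beta$, $z\ge\beta v(r)$ and $0<q\le r$. By \eqref{bridge} and \eqref{over}, the event $Z_{t-q}<\beta'v(q)$ has $P^*_{t-r,z}$-probability at most $2e^{-cv(q)}$. On its complement we use the upper bound in \eqref{apriori}. This gives
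\begin{equation}\label{kill}
E^*_{t-r,z}\,\kappa(u(t-q,Z_{t-q}))\le2e^{-cv(q)}+Ce^{q-\beta'^2v(q)/2}.
\end{equation}
Choose $\beta'\in(\beta_e,\beta)$. By (H2), the right side is at most $Ce^{-cq}$ for $q\ge1$. Since $\kappa\le1$, we get $E^*_{t-r,z}K_t\le C$. The lemma follows from \eqref{density} and Jensen's inequality.
\end{proof}

For the last lemma we need Bramson's results on standard BBM. For $g\in\GG$ let
\[
\omega_g(r,x)=1-\E\prod_k\big(1-g(x-\bar x_k(r))\big),
\]
and write $\omega$ when $g=\one_{(-\infty,0)}$. Let $\bar m(r)=\sqrt2r-\frac3{2\sqrt2}\log r$. The following facts are from \cite{Br}. The second is Proposition 8.3 there, in the form given in \cite[Proposition 4.3]{ABK}.

\begin{itemize}
\item[(B1)] As $r\to\infty$, $\omega_g(r,\bar m(r)+\cdot)$ converges uniformly to a solution of \eqref{wave} with $\theta=\sqrt2$. Each such solution is asymptotic to a positive multiple of $xe^{-\sqrt2x}$ at $+\infty$.
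\item[(B2)] There is $\gamma(R)\to1$, as $R\to\infty$, such that $\gamma(R)^{-1}\psi_g\le\omega_g(r,x)\le\gamma(R)\psi_g$ for $R$ large, $r\ge8R$ and $x\ge\bar m(r)+8R$. Here, with $X=x-\sqrt2r$,
\[
\psi_g=\frac{e^{-\sqrt2X}}{\sqrt{2\pi(r-R)}}\int_0^\infty\omega_g(R,y+\sqrt2R)\,e^{\sqrt2y-\frac{(y-X)^2}{2(r-R)}}\Big(1-e^{-2y\frac{x-\bar m(r)}{r-R}}\Big)dy .
\]
\end{itemize}

\begin{proof}[Proof of Lemma \ref{end}]
\emph{The case $\sigma_e=\infty$.} Let $z_t/v(1)\to\beta_e$ and $d\in\R$. Apply \eqref{kill} with $r=1$, $z=z_t+d$ and $\beta=\beta_e/2$. Since $v(q)\to\infty$ for each $q>0$, dominated convergence gives $E^*_{t-1,z_t+d}K_t\to0$. Under the same law, $-Z_t$ converges to an exponential variable of parameter $\beta_e$. Also $\bar u(t-1,z_t+d)/\bar u(t-1,z_t)\to e^{-\beta_ed}$. As $u_g\le u$, formula \eqref{fk} yields
\[
\frac{u_g(t-1,z_t+d)}{\bar u(t-1,z_t)}\longrightarrow e^{-\beta_ed}\int_0^\infty\beta_ee^{-\beta_ez}g(-z)dz=e^{-\beta_ed}\,\Gamma_g .
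\]
This includes the case $u_g=u$, where $\Gamma_g=1$. Both assertions follow.

\emph{The case $\sigma_e<\infty$.} Put $\hat g=g(\sigma_e\,\cdot)$. For fixed $r$, (H2) gives $u_g(t-r,z)\to\omega_{\hat g}(r,z/\sigma_e)$ locally uniformly in $z$, and similarly for $u$ and $\bar u$. The limits are positive. Let $\hat d=d_g/\sigma_e=\rho^{-1}\log\Gamma_g$. For the first assertion it suffices to show that
\begin{equation}\label{goal}
\omega_{\hat g}(r,x_r+\hat d)/\omega(r,x_r)\to1
\end{equation}
along every sequence with $r\to\infty$ and $x_r/r\to\rho$.

Suppose first that $x_r-\bar m(r)\to\infty$. Let $a=\rho-\sqrt2$ and $X=x_r-\sqrt2r$. For fixed $R$, the function $\omega_{\hat g}(R,\cdot)$ has Gaussian decay. So dominated convergence shows that the function in (B2), evaluated at $x_r+d$, satisfies
\begin{equation}\label{psi}
\psi_{\hat g}\sim e^{-\rho d}\,J_{\hat g}(R)\,\frac{x_r-\bar m(r)}{\sqrt{2\pi}\,r^{3/2}}\,e^{-\sqrt2X-\frac{X^2}{2(r-R)}},
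\end{equation}
where
\[
J_{\hat g}(R)=\int_0^\infty\omega_{\hat g}(R,y+\sqrt2R)\,e^{\rho y}\,\frac{1-e^{-2ay}}a\,dy\in(0,\infty).
\]
The last fraction is read as $2y$ if $a=0$. Write $J$ for the same integral with $\omega$ in place of $\omega_{\hat g}$, and take $\gamma(R)$ valid for both functions. All limit points of $e^{\rho d}\omega_{\hat g}(r,x_r+d)/\omega(r,x_r)$ then lie within a factor $\gamma(R)^2$ of $J_{\hat g}(R)/J(R)$. Letting $R\to\infty$, we see that this expression has a limit that depends neither on $d$ nor on the sequence.

To compute the limit, take $x_r=\rho r$ and $d=0$. Since $\hat g$ vanishes on $[0,\infty)$,
\[
\frac{\omega_{\hat g}(r,\rho r)}{\omega(r,\rho r)}=\E\Big[1-\prod_k\big(1-\hat g(\rho r-\bar x_k(r))\big)\,\Big|\,\bar M(r)>\rho r\Big].
\]
By \eqref{cluster} this tends to $\Gamma_g$. The discontinuities of $\hat g$ do not matter, because $\mathbf e$ has a density. So \eqref{goal} holds for these sequences.

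By passing to subsequences, it remains to treat the case where $x_r-\bar m(r)$ is bounded above. Then $\rho=\sqrt2$. By (B1), the limiting waves of $\omega$ and $\omega_{\hat g}$ are of the form $\varphi$ and $\varphi(\cdot-d')$. If $x'_r-\bar m(r)\to\infty$ slowly enough, the tail asymptotics in (B1) give $\omega_{\hat g}(r,x'_r)/\omega(r,x'_r)\to e^{\sqrt2d'}$. Comparing with the previous paragraph, we find $d'=\hat d$. Now \eqref{goal} follows from the uniform convergence in (B1), as the denominator stays away from zero.

Finally let $\rho>\sqrt2$, so that $a>0$. We have
\[
e^r\,\PP(B_r>x_r)\sim\frac{e^{-\sqrt2X-X^2/(2r)}}{\rho\sqrt{2\pi r}} .
\]
By \eqref{psi}, all limit points of $\omega(r,x_r)/(e^r\PP(B_r>x_r))$ lie within a factor $\gamma(R)$ of $\rho a\,e^{-a^2R/2}J(R)$. So this ratio has a positive limit $\chi$ that does not depend on the sequence, as was also shown in \cite[Proposition 3.1]{BH14}. This is the second assertion.
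\end{proof}

\end{document}
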